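\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,mdframed,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{fact}{Fact}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcounter{para}
\newcommand{\para}[1]{\par\medskip\refstepcounter{para}\noindent\textbf{\S\thepara.\ #1}\ }
\newcommand{\E}{\mathop{\mathbf E}}
\newcommand{\KL}[2]{\mathrm{KL}(#1\,\|\,#2)}
\newcommand{\X}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\OI}{\{0,1\}}
\newcommand{\eps}{\varepsilon}

\title{Partition arguments for any number of players}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compare the $k$-party ``number in hand'' communication complexity of a total function with the two-party complexities obtained by merging the players into two coalitions. The number of players is not assumed to be constant.

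If every such cut of a Boolean function has a deterministic protocol of cost $c$, then the function has a deterministic $k$-party protocol of cost $(kc)^{O(\log k)}$. Only $\lceil\log k\rceil$ of the cuts are needed.

For randomised protocols an exponential gap is known already with three players. We show that it can only arise from highly correlated inputs: under a distribution of total correlation $\Gamma$, cost $(\Gamma+1)^2(kc)^{O(\log k)}$ suffices. This theorem holds for estimating any total $[0,1]$-valued function, and in that generality we prove that the exponent $\Theta(\log k)$ is optimal.

To pass from randomised to deterministic protocols, we extend the rank theorems of Nisan--Wigderson and Lov\'asz--Saks to tensors of every order $k$, with a loss polynomial in $k$.
\end{abstract}

\section{Introduction}

Let $f(x_1,\dots,x_k)$ be a total Boolean function, to be computed by $k$ players who share a blackboard and hold one argument each. Denote its deterministic complexity by $D(f)$. Dividing the players into two coalitions, with free communication inside each, gives a two-party problem that is no harder than $f$. The largest complexity $c$ of such a \emph{cut} is therefore a lower bound on $D(f)$, known as the \emph{partition argument}. How much can it lose?

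Draisma, Kushilevitz and Weinreb~\cite{DKW} raised this question. They showed that the loss can be exponential for randomised protocols, for non-deterministic protocols and for search problems. For deterministic computation of total functions they bounded the loss assuming a multi-party log-rank conjecture. Gavinsky~\cite{Gav} proved an unconditional polynomial bound for three players of whom one only listens, and left unrestricted interaction open.

We will see (Theorem~\ref{t:main}) that for every $k$ and every total $f$,
\[
D(f)\le (kc)^{O(\log k)}.
\]
This is polynomial in $c$ for fixed $k$, and it stays quasi-polynomial when $k$ is as large as a polynomial in $c$. Thus, with $n$-bit arguments, poly-logarithmic cuts force $D(f)\le n^{o(1)}$ for up to $2^{o(\sqrt{\log n})}$ players. It also follows that every two-party upper bound in terms of rank carries over to $k$ players (Corollary~\ref{c:logrank}).

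The core of the proof is a statement about \emph{randomised} protocols, where partition arguments are known to fail. It identifies the cause of that failure. If the cuts have randomised cost $c$ and the input distribution has total correlation $\Gamma$, then $(\Gamma+1)^2(kc)^{O(\log k)}$ bits suffice for the $k$ players (Theorem~\ref{t:rand}). The same holds for estimating a function with values in $[0,1]$. For such functions the growing exponent is unavoidable: we construct one whose cuts all cost $n^{O(1)}$, while the $k$ players need $n^{\Omega(\log k)}$ bits under a distribution of poly-logarithmic correlation (Theorem~\ref{t:lower}).

The difficulty is that a coalition's message may be an arbitrarily hard function of its members' inputs, so the two-party protocols cannot be simulated. We never run them. Their transcripts are collected in a short string of imaginary \emph{advice}, given which the inputs look independent as far as $f$ can tell. The actual players only announce guesses of the advice. Once further guesses carry no information about it, a disjointness-type argument shows that the advice has become irrelevant.

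Finally, to remove the error we need to turn large monochromatic boxes into a protocol. For two players this rests on the fact that one side of a monochromatic rectangle has about half the rank. With three or more players, all the flattening ranks can stay almost unchanged when any one side is restricted. We use a weighted substitute for rank that always drops (Theorem~\ref{t:boxes}).

\subsection*{Related work}

The closest works are \cite{DKW} and \cite{Gav}. Separating families of cuts, and the rank bound that they imply, come from \cite{DKW}. Dolev and Feder~\cite{DF} relate multi-party determinism to multi-party non-determinism, whereas our main theorem starts from two-party information only. Two-party complexity under distributions of bounded correlation was studied by Bottesch, Gavinsky and Klauck~\cite{BGK}.

For $k=2$, the two parts of Theorem~\ref{t:boxes} are due to Nisan and Wigderson~\cite{NW} and to Lov\'asz and Saks~\cite{LS}. The use of low rank to remove a small error is due to Gavinsky and Lovett~\cite{GL}. Our weighted rank is in the spirit of Strassen's support functionals~\cite{Str} and Derksen's $G$-stable rank~\cite{Der}.

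Announcing samples until they become nearly independent is the ``pinning'' or ``correlation rounding'' technique~\cite{Mon,RT}. The monotonicity of correlation under interaction is standard in secret-key agreement (see~\cite{CN}). Claim~\ref{c:block} is a variant of the usual lower-bound arguments for disjointness~\cite{Raz,BJKS}.

\section{Preliminaries and definitions}

All input sets are finite, $k\ge2$, and logarithms are binary. Constants hidden by $O(\cdot)$ and $\Omega(\cdot)$ are absolute. Let $\X=\X_1\times\dots\times\X_k$. For $C\subseteq[k]$, the coordinates of $x\in\X$ that lie in $C$ are denoted by $x_C$. A \emph{box} is a product $B=B_1\times\dots\times B_k$ of non-empty sets $B_j\subseteq\X_j$.

For a distribution $P$ on $\X$ we write $P^C$ and $P^j$ for its marginals, and $\varphi(P)$ for $\E_{x\sim P}\varphi(x)$. Total variation distance is denoted by $\|P-Q\|$. We use Pinsker's inequality in the form $\KL PQ\ge2\|P-Q\|^2$.

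Fix a field. A function $F$ from $\X$ to this field has \emph{rank at most $r$} if, for every $j$, the functions of $x_j$ obtained by fixing the other arguments span a space $V_j$ of dimension at most $r$. Then $F\in V_1\otimes\dots\otimes V_k$. We always take $r\ge2$. If $f$ has rank at most $r$, then $1-f$ has rank at most $r+1$.

\subsection{Communication complexity}

Player $j$ holds $x_j$. The content of the blackboard, together with the public coins if there are any, determines the next speaker and the final answer. The cost of a protocol is the maximal number of bits written.

A deterministic protocol of cost $q$ partitions $\X$ into at most $2^q$ boxes. In a private-coin protocol, the probability of a given transcript is a product of $k$ factors, each depending on one input. So a product distribution remains a product when it is conditioned on the transcript.

\begin{definition}[Cuts]
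A \emph{cut} is a set $\emptyset\ne S\subsetneq[k]$. It defines a two-party setting in which Alice holds $x_S$ and Bob holds the other coordinates. For $f:\X\to\OI$, let $D^S(f)$ be the deterministic complexity in this setting. For $\varphi:\X\to[0,1]$, let $R^S_\gamma(\varphi)$ be the least cost of a public-coin protocol whose acceptance probability is within $\gamma$ of $\varphi(x)$ for every $x\in\X$.
\end{definition}

For Boolean functions, $R^S_\gamma$ is the usual randomised complexity with error $\gamma$.

\begin{definition}[Separating families]
Cuts $S_1,\dots,S_h$ are \emph{separating} if every two players are on opposite sides of one of them. Let $\cP_\ell$ be the partition of $[k]$ into the non-empty \emph{cells} determined by $S_1,\dots,S_\ell$. A \emph{split of level $\ell$} is a cell $C\in\cP_{\ell-1}$ for which both $C'=C\cap S_\ell$ and $C''=C\setminus S_\ell$ are non-empty.
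\end{definition}

Here $\cP_0=\{[k]\}$, the cells of $\cP_h$ are singletons, and there are exactly $k-1$ splits. We discard any cut that splits nothing, so $h<k$. Binary digits give a separating family with $h=\lceil\log k\rceil$. If $C$ is a split of level $\ell$, then fixing the inputs outside $C$ turns a protocol for the cut $S_\ell$ into a protocol between $C'$ and $C''$.

\subsection{Correlation}

\begin{definition}[Total correlation]
For $x\sim P$ let
\[
\Gamma_\ell(x)=\sum_{C\in\cP_\ell}H(x_C)-H(x).
\]
The \emph{total correlation} of $P$ is $\Gamma(P)=\Gamma_h(x)$. For a random variable $V$, we write $\Gamma_\ell(x\mid V)$ for the average of $\Gamma_\ell$ over the conditional distributions of $x$.
\end{definition}

Clearly $0\le\Gamma_\ell\le\Gamma_h$. Moreover, $\Gamma_\ell(x)$ is the minimum of $\KL PQ$ over all $Q$ under which the cells of $\cP_\ell$ are independent. It is attained at $Q=\bigotimes_{C\in\cP_\ell}P^C$.

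\begin{fact}\label{f:corr}
Let $x\sim P$ and $Q=\bigotimes_{C\in\cP_\ell}P^C$.
\begin{enumerate}[label=(\roman*),noitemsep]
\item If $V$ is a $b$-bit string, then $\Gamma_\ell(x\mid V)\le\Gamma_\ell(x)+b$.
\item Let $V$ be the transcript of a private-coin protocol whose parties are the cells of $\cP_\ell$. Let $V_P$ and $V_Q$ be its distributions on inputs from $P$ and from $Q$. Then $\Gamma_\ell(x\mid V)\le\Gamma_\ell(x)-\KL{V_P}{V_Q}$.
\end{enumerate}
\end{fact}

\begin{proof}
For (i), use $H(x_C\mid V)\le H(x_C)$ and $H(x\mid V)\ge H(x)-b$. For (ii), the chain rule gives
\[
\KL PQ=\KL{V_P}{V_Q}+\E_{v\sim V_P}\KL{P_v}{Q_v},
\]
where the subscript denotes conditioning on $V=v$. The cells are independent under $Q_v$, so the last term is at least $\Gamma_\ell(x\mid V)$.
\end{proof}

\section{Randomised partition arguments under bounded correlation}

Suppose that a protocol is run on $x\sim P$, and let $P_\tau$ be the distribution of $x$ given the transcript $\tau$. An observer who treated the inputs as independent would estimate $\varphi(x)$ by
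\[
\widehat\varphi(\tau)=\varphi\big(P_\tau^1\otimes\dots\otimes P_\tau^k\big).
\]
We will construct a protocol for which this estimate is accurate. Its particular form will matter in Section~\ref{s:det}.

\begin{theorem}\label{t:rand}
Let $\varphi:\X\to[0,1]$, $\delta\in(0,\frac12]$ and $\gamma=\delta/(13k)$. Let $S_1,\dots,S_h$ be separating cuts with $R^{S_\ell}_\gamma(\varphi)\le b$ for all $\ell$, where $b\ge1$ is an integer. Then for every distribution $P$ there is a private-coin $k$-party protocol of cost
\[
(\Gamma(P)+1)^2\cdot(kb/\delta)^{O(h)}
\]
whose transcript $T$ on $x\sim P$ satisfies $\E|\varphi(x)-\widehat\varphi(T)|\le\delta$.
\end{theorem}

The dependence on $\Gamma(P)$ cannot be dropped. In \cite{DKW} there is a three-party function whose cuts have randomised cost $O(\log n)$ and whose own randomised cost is $\Omega(n)$. By the minimax theorem it is hard under some distribution.

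Until the theorem is proved we keep its assumptions and let
\[
A=\lceil3b/\gamma^2\rceil,\qquad m=A^h.
\]

\subsection{When advice is irrelevant}

Let $x\sim P$ and let $W$, the \emph{advice}, be jointly distributed with $x$. Denote by $\pi$ the distribution of $W$, and by $P_w$ that of $x$ given $W=w$. A \emph{guess} of player $j$ is a fresh sample from the distribution of $W$ given $x_j$. A single guess is distributed according to $\pi$, but several guesses are correlated through $x_j$. The next lemma says that the advice can matter only if this correlation is noticeable for some player.

\begin{lemma}\label{l:advice}
Let $\beta_j$ be the distance between $\pi^m$ and the joint distribution of $m$ guesses of player $j$. Then
\[
\E_{w\sim\pi}\Big|\varphi\Big(\bigotimes_jP_w^j\Big)-\varphi\Big(\bigotimes_jP^j\Big)\Big|\le2\sum_j\beta_j+8(k-1)\gamma.
\]
\end{lemma}

We first prove a two-party statement. Call the possible values of $W$ \emph{labels}. A \emph{fresh} label is an independent sample from $\pi$.

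\begin{claim}\label{c:block}
Alice and Bob each receive a list of $n\ge As$ labels. Each turns the list into an input, using private randomness and ignoring the order of the list. Let $\psi$ be a $[0,1]$-valued function of the two inputs with $R_\gamma(\psi)\le b$. Let $\psi_0$ be its expectation when all $2n$ labels are fresh. Let $\psi_u$ be its expectation when both lists begin with the $s$-tuple $u$ and the other labels are fresh. Then $\E_{u\sim\pi^s}|\psi_u-\psi_0|\le4\gamma$.
\end{claim}

\begin{proof}
Fix the coins of the protocol for $\psi$, and let $\lambda=\pi^s$. First let all labels be fresh. Denote by $p(t)$ the probability of the transcript $t$. Let $\lambda'_t$ and $\lambda''_t$ be the distributions, given $t$, of the first $s$ labels of Alice and of Bob.

Alice's list contains $A$ independent blocks of length $s$, and each has the same joint distribution with the transcript. The transcript has entropy at most $b$, so its mutual information with the first block is at most $b/A$. By Pinsker's inequality, $\E_t\|\lambda'_t-\lambda\|\le\sqrt{b/(2A)}\le\gamma/2$. The same holds for Bob.

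Now let both lists begin with a common $u\sim\lambda$. Since $t$ corresponds to a rectangle, Bayes' rule shows that the pair $(u,t)$ has probability
\[
\lambda(u)\,p(t)\cdot\frac{\lambda'_t(u)}{\lambda(u)}\cdot\frac{\lambda''_t(u)}{\lambda(u)}.
\]
For $y,z\ge0$ we have $1-yz\le(1-y)_++(1-z)_+$. Hence the distance between this distribution and $\lambda\otimes p$ is at most $\E_t(\|\lambda'_t-\lambda\|+\|\lambda''_t-\lambda\|)\le\gamma$. So the acceptance probability given $u$ differs from that on fresh lists by at most $2\gamma$ on average. Averaging over the coins, and allowing error $\gamma$ in each of the two experiments, gives the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:advice}]
For a list $I$ of $m$ labels, let $K_j(I)$ be the distribution of $x_j$ given that the guesses of player $j$ are $I$. If $I$ has probability zero, let $K_j(I)=P^j$. This does not depend on the order of $I$. In all the experiments below, each player $j$ receives a list $I$ and privately draws an input from $K_j(I)$.

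\para{The guesses can be replaced by fresh labels.}\label{p:fresh}
Let $g_0$ be the expectation of $\varphi$ when all lists are fresh. Let $g(w)$ be its expectation when every list consists of $w$ and $m-1$ fresh labels.

If $I$ is distributed as the true guesses, then a sample from $K_j(I)$ has distribution $P^j$. Given that the first guess is $w$, it has distribution $P^j_w$. The first guess is distributed exactly as $\pi$, so conditioned on it the other $m-1$ guesses are at average distance $\beta_j$ from $\pi^{m-1}$. Therefore
\[
\Big|g_0-\varphi\Big(\bigotimes_jP^j\Big)\Big|\le\sum_j\beta_j,
\qquad
\E_w\Big|g(w)-\varphi\Big(\bigotimes_jP^j_w\Big)\Big|\le\sum_j\beta_j.
\]

It remains to compare $g(w)$ with $g_0$. Claim~\ref{c:block} does not apply directly, because a coalition can recognise $w$ as the label common to its members. We will hide $w$ among other common labels.

\para{Sharing labels along the splits has little effect.}\label{p:links}
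Let $n_0,\dots,n_h$ be non-negative integers with $n_\ell\ge An_{\ell-1}$. Give the cell $[k]\in\cP_0$ a list of $n_0$ fresh labels. Give each cell of $\cP_\ell$ the list of the cell of $\cP_{\ell-1}$ that contains it, extended to length $n_\ell$ by fresh labels. The players draw their inputs from the lists of level $h$, possibly after appending a fixed label. To \emph{unlink} a split $C$ means to give $C'$ and $C''$ entirely fresh lists instead.

Unlink the splits one by one, in order of increasing level. Consider the moment when a split $C$ of level $\ell$ is reached. The list of $C$ consists of fresh labels that no player outside $C$ uses. So the inputs outside $C$ are independent of those inside, and their distribution is unaffected by this step. Fix them. What remains is the setting of Claim~\ref{c:block} for $C'$ and $C''$, with $s=n_{\ell-1}$, $n=n_\ell$ and the protocol for $S_\ell$.

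Thus each of the $k-1$ steps changes the expectation of $\varphi$ by at most $4\gamma$. At the end, all lists of level $h$ are fresh.

\para{Comparing $g(w)$ with $g_0$.}
Take $n_\ell=A^\ell$. Let $G(w)$ be the expectation of $\varphi$ before any unlinking, given that the list of $[k]$ is $(w)$. At the first step the shared tuple is $w$ itself, so Claim~\ref{c:block} bounds the absolute change on average over $w$. Adding the other steps, we get $\E_w|G(w)-g_0|\le4(k-1)\gamma$.

For fixed $w$, the experiment defining $G(w)$ is also the experiment of \S\ref{p:links} with $n_\ell=A^\ell-1$ and with $w$ appended to every final list. Unlinking all splits in this description gives $|G(w)-g(w)|\le4(k-1)\gamma$. Together with \S\ref{p:fresh}, these two bounds prove the lemma.
\end{proof}

\subsection{Constructing the protocol}

\begin{proof}[Proof of Theorem~\ref{t:rand}]
We build a protocol with transcript $T$ together with an advice string $W$, which is a function of $(x,T)$. The players do not know $W$, but they know its joint distribution with $x$ and $T$. A guess of player $j$ now means a sample from the distribution of $W$ given $(x_j,T)$. It is arbitrary if the condition has probability zero.

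For a value $v$ of $(T,W)$, let $P_v$ be the conditional distribution of $x$. For a split $C$, let
\[
\Delta_C(v)=\max_z\Big|\varphi_z\big(P_v^C\big)-\varphi_z\big(P_v^{C'}\otimes P_v^{C''}\big)\Big|,
\]
where $\varphi_z$ is $\varphi$ with the inputs outside $C$ fixed to $z$. The construction is as follows.

\begin{mdframed}
\begin{enumerate}[leftmargin=*]
\item Let $T$ be empty. Let $W=\lfloor\varphi(x)/\gamma\rfloor$, written with $a=\lceil\log(1/\gamma+1)\rceil$ bits.
\item\label{st:advice} If some split $C$ has $\E_v\Delta_C(v)>3\gamma$, then:
\begin{itemize}[noitemsep]
\item for each $v$, choose a deterministic $b$-bit protocol between $C'$ and $C''$ whose transcripts under $P_v^C$ and under $P_v^{C'}\otimes P_v^{C''}$ are at distance at least $\Delta_C(v)-2\gamma$;
\item append its transcript on $x_C$, padded to $b$ bits, to $W$;
\item return to Step~\ref{st:advice}.
\end{itemize}
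\item\label{st:guess} Let $\pi_T$ be the distribution of $W$ given $T$. If for some $j$ the distribution of $m$ guesses of player $j$, given $T$, is at average distance more than $\gamma$ from $\pi_T^m$, then:
\begin{itemize}[noitemsep]
\item extend the protocol by having player $j$ announce $m-1$ guesses;
\item return to Step~\ref{st:advice}.
\end{itemize}
\item Stop.
\end{enumerate}
\end{mdframed}

The protocols required in Step~\ref{st:advice} exist: take the protocol for the corresponding cut, substitute the maximising $z$, and fix the coins in the best way. Only Step~\ref{st:guess} involves actual communication. We measure progress by
\[
\Psi=H(W\mid T)+\sum_{\ell=1}^hA^{h-\ell+1}\,\Gamma_\ell(x\mid T,W)\ \ge\ 0.
\]
By Fact~\ref{f:corr}(i), its initial value is at most $\Psi_0=3A^h(\Gamma(P)+a)$.

\para{Step~\ref{st:advice} decreases $\Psi$ by at least $b$.}\label{p:a}
Let $\ell$ be the level of $C$. Apply Fact~\ref{f:corr}(ii) to each $P_v$. By the inequalities of Pinsker and Jensen, $\Gamma_\ell(x\mid T,W)$ drops by at least $\gamma^2$.

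For $\ell'<\ell$ the set $C$ lies within one cell of $\cP_{\ell'}$, so the same fact shows that $\Gamma_{\ell'}$ does not grow. The term $H(W\mid T)$ and each $\Gamma_{\ell'}$ with $\ell'>\ell$ grow by at most $b$. The total change is at most
\[
-\gamma^2A^{h-\ell+1}+b\,(1+A+\dots+A^{h-\ell})\le A^{h-\ell}(2b-\gamma^2A)\le-b.
\]

\para{Step~\ref{st:guess} decreases $\Psi$ by at least $\gamma^2/m$.}\label{p:b}
Let $W_1,\dots,W_m$ be guesses of player $j$. Given $(x_j,T)$, the variables $W,W_1,\dots,W_m$ are independent and identically distributed. So they are exchangeable given $T$. Pinsker's inequality, the chain rule and exchangeability give
\[
\gamma^2\le\sum_{i=1}^mI(W_i:W_1\dots W_{i-1}\mid T)\le m\cdot I(W:W_1\dots W_{m-1}\mid T).
\]
Hence the announcement reduces $H(W\mid T)$ by at least $\gamma^2/m$. Given $(T,W)$, it is a private-coin message of a single player. By Fact~\ref{f:corr}(ii), no $\Gamma_\ell$ grows.

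\para{The protocol is short.}
By \S\ref{p:a}, the advice never has more than $a+\Psi_0\le2\Psi_0$ bits. By \S\ref{p:b}, there are at most $m\Psi_0/\gamma^2$ announcements, each of at most $2m\Psi_0$ bits. So the construction stops, and the cost is at most
\[
2m^2\Psi_0^2/\gamma^2=(\Gamma(P)+1)^2\cdot(kb/\delta)^{O(h)}.
\]

\para{The estimate is accurate.}
Consider the final $T$ and $W$, and let $v$ be their value. The advice begins with $\lfloor\varphi(x)/\gamma\rfloor$, so $|\varphi(x)-\varphi(P_v)|\le\gamma$.

Pass from $P_v$ to $\bigotimes_jP_v^j$ by going through the splits in order of level, each time replacing the factor $P_v^C$ by $P_v^{C'}\otimes P_v^{C''}$. At that moment the inputs outside $C$ are independent of $x_C$, so the expectation of $\varphi$ changes by at most $\Delta_C(v)$. Since Step~\ref{st:advice} no longer applies,
\[
\E\Big|\varphi(P_v)-\varphi\Big(\bigotimes_jP_v^j\Big)\Big|\le3(k-1)\gamma.
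\]
Now apply Lemma~\ref{l:advice} conditionally on each value of $T$. Since Step~\ref{st:guess} no longer applies,
\[
\E\Big|\varphi\Big(\bigotimes_jP_v^j\Big)-\widehat\varphi(T)\Big|\le2k\gamma+8(k-1)\gamma.
\]
The three errors add up to at most $13k\gamma=\delta$.
\end{proof}

Totality was used throughout. The hybrid distributions leave the support of $P$, and the protocols for different cuts have to estimate the same function there.

\subsection{The exponent $\log k$ is necessary}

Could one obtain an exponent independent of $k$ by using all the cuts? We will see that for Theorem~\ref{t:rand} this is impossible.

\begin{fact}[Gronemeier~\cite{Gro}]\label{f:disj}
Let $k$ players hold subsets of $[m]$. It is promised that the sets either are pairwise disjoint, or have one common element and are otherwise pairwise disjoint. Distinguishing these cases with error $1/3$ requires $\Omega(m/k)$ bits of randomised blackboard communication.
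\end{fact}

\begin{theorem}\label{t:lower}
For all $k=2^h\ge2$ and all integers $n\ge2$ there are a function $\varphi:\X\to[0,1]$ and a distribution $P$ with $\Gamma(P)=O(kh\log n)$, such that:
\begin{enumerate}[label=(\roman*),noitemsep]
\item $R^S_\gamma(\varphi)\le2^{O(k)}\gamma^{-2}n^2\log n$ for every cut $S$ and every $\gamma\in(0,1)$;
\item every $k$-party protocol that estimates $\varphi$ with mean absolute error at most $1/20$ under $P$ has cost $\Omega(n^{\log k}/k)$.
\end{enumerate}
\end{theorem}

For $k\le\log n$ and $\delta=1/20$, the parameter $b$ of Theorem~\ref{t:rand} is here $n^{O(1)}$, while the required cost is $b^{\Omega(\log k)}$.

\begin{proof}
Let $m=n^h$ and $N=100k^2m^2$. Each player holds an $m$-element subset of $[N]$. For non-empty $J\subseteq[k]$ let
\[
\nu_J=\Big|\bigcap_{j\in J}x_j\Big|,\qquad\theta_J=n^{h-\lfloor\log|J|\rfloor}.
\]
Let $\rho(y)$ equal $1$ for $y\le1$, equal $0$ for $y\ge2$, and be linear in between. Define
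\[
\varphi(x)=\mathbf 1[\nu_{[k]}\ge1]\cdot\rho\Big(\max_J\nu_J/\theta_J\Big).
\]

\para{Every cut is easy.}
Each side announces $\nu_J$ for all sets $J$ that it contains. If one of these is at least $2\theta_J$, the parties reject, which is correct. Otherwise the larger side has fewer than $2n$ elements common to all its members. It sends them, and this determines $\mathbf 1[\nu_{[k]}\ge1]$.

Let $J$ meet both sides, and let $J_0$ be the larger of its two parts. Then $|J_0|\ge|J|/2$, so $\nu_{J_0}<2\theta_{J_0}\le2n\theta_J$. If $\nu_{J_0}=0$, then $\nu_J=0$. Otherwise the holder of $J_0$ sends $t=\lceil4^kn^2/\gamma^2\rceil$ independent uniform elements of $\bigcap_{j\in J_0}x_j$, and the other side says which of them lie in $\bigcap_{j\in J\setminus J_0}x_j$. This gives an unbiased estimate of $\nu_J/\theta_J$ with standard deviation at most $n/\sqrt t\le2^{-k}\gamma$.

The parties substitute the estimates into the formula for $\varphi$ and accept with the resulting probability. As $\rho$ is $1$-Lipschitz and there are fewer than $2^k$ estimates, the acceptance probability is within $\gamma$ of $\varphi(x)$. The cost is $O(2^kt\log N)$, and $\log N=O(h\log n)$.

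\para{The $k$-party problem is hard.}
To sample from $P$, toss a fair bit $\alpha$. If $\alpha=0$, choose the sets independently and uniformly. If $\alpha=1$, choose a uniform $w\in[N]$ and then independent uniform sets containing $w$. The density of $P$ relative to the uniform distribution is at most $N^k$, so $\Gamma(P)\le k\log N$.

Call the outcome \emph{clean} if no two sets share an element other than the planted one. For either value of $\alpha$, this fails with probability at most $\binom k2m^2/(N-1)\le1/100$. On clean outcomes $\varphi(x)=\alpha$. Round a given estimate with mean error at most $1/20$ to the nearest bit. Conditioned on a clean outcome and on either value of $\alpha$, this bit is wrong with probability at most $\frac1{10}\big/\frac{99}{200}<\frac13$.

Given an instance of the problem in Fact~\ref{f:disj}, the players pad their sets to size $m$ with private dummy elements and apply a public random permutation of $[N]$. The result is distributed as $P$ conditioned on a clean outcome and on the corresponding $\alpha$. So the protocol has cost $\Omega(m/k)$.
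\end{proof}

\section{Monochromatic boxes vs.\ determinism}\label{s:boxes}

This section does not involve cuts, and it is valid over every field.

\begin{theorem}\label{t:boxes}
Let $f:\X\to\OI$ have rank at most $r$.
\begin{enumerate}[label=(\roman*),noitemsep]
\item If every box $Y$ contains a monochromatic box of size at least $2^{-p}|Y|$, then $D(f)=O\big(k^2\log r\cdot(p+\log r)\big)$.
\item If $f^{-1}(0)$ or $f^{-1}(1)$ is a union of at most $2^p$ boxes, then $D(f)=O\big(k^2\log r\cdot(p+k)\big)$.
\end{enumerate}
\end{theorem}

The protocols will reduce the following quantity.

\begin{definition}[Weighted rank]
Let $F\ne0$ be a function on a box $Y$. A \emph{system} for $F$ consists of finite families $E_j$ of functions on $Y_j$, with a positive real weight $\sigma(e)$ for each member, such that
\[
F\in\operatorname{span}\Big\{e_1\otimes\dots\otimes e_k\ :\ e_j\in E_j,\ \prod_j\sigma(e_j)\ge1\Big\}.
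\]
Its \emph{cost} is $\prod_j\sum_{e\in E_j}\sigma(e)$. Let $\Phi(F)$ be the infimum of the costs, and let $\Phi(0)=0$.
\end{definition}

If $F\ne0$, some tuple has weight at least $1$, so $\Phi(F)\ge1$. If $F$ has rank at most $r$, then bases with unit weights give $\Phi(F)\le r^k$. Restriction to a smaller box does not increase $\Phi$.

Call $B_j\subseteq Y_j$ \emph{good for $F$} if replacing $Y_j$ by $B_j$, with the other sides unchanged, multiplies $\Phi(F)$ by at most $1-\frac1{4k}$.

\begin{lemma}\label{l:good}
If $F\ne0$ vanishes on a box $B\subseteq Y$, then some side $B_j$ is good for $F$.
\end{lemma}

\begin{proof}
Take a system of cost at most $(1+\frac1{4k})\Phi(F)$. Go through each $E_j$ in order of non-increasing weight. Call a member \emph{redundant} if on $B_j$ it agrees with a linear combination, possibly empty, of the earlier non-redundant members. In that case subtract this combination from it and keep its weight. Every old member is a combination of new members of no smaller weight, so we still have a system, of the same cost.

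Now the redundant members vanish on $B_j$, and the others are linearly independent on $B_j$. Expand $F$ in the tuples of weight at least $1$ and restrict to $B$. Only the tuples with no redundant member survive, and they are linearly independent there. So their coefficients are zero, and every tuple that actually occurs contains a redundant member.

Let $s_j$ be the fraction of the weight of $E_j$ carried by its redundant members. Double the weights of all redundant members, and then halve all weights in $E_1$. The result is again a system for $F$, and the cost is multiplied by $\frac12\prod_j(1+s_j)$. If all $s_j$ were at most $\frac1{2k}$, the new cost would be at most $\frac98\cdot\frac12\exp(\frac12)\cdot\Phi(F)<\Phi(F)$, which is impossible.

So $s_j>\frac1{2k}$ for some $j$. Return to the weights before doubling. When $Y_j$ is replaced by $B_j$, the redundant members of $E_j$ can be deleted. This leaves cost at most $(1-\frac1{2k})(1+\frac1{4k})\Phi(F)\le(1-\frac1{4k})\Phi(F)$.
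\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:boxes}]
In both parts the players maintain a box $Y\ni x$ and stop as soon as $f$ is constant on it. Goodness refers to the current $Y$.

\para{Large monochromatic boxes.}
A Boolean matrix of rank $r$ has at most $2^r$ distinct rows. Keeping one copy of each, we may assume that $|\X_j|\le2^r$.

For each $j$, start with $Z_j=Y_j$. As long as possible, remove from $Z_j$ a non-empty subset of size at least $2^{-p}|Z_j|$ that is good for $f$ or for $1-f$. Some $Z_j$ must end up empty. Otherwise $\prod_jZ_j$ would contain a monochromatic box of relative size at least $2^{-p}$, and by Lemma~\ref{l:good} one of its sides could still be removed.

For that $j$, the set $Y_j$ has been partitioned into at most $2^pr+1$ good sets. Player $j$ names the one containing $x_j$, and it replaces $Y_j$. This takes $O(p+\log r)$ bits.

The product $\Phi(f)\Phi(1-f)$ is initially at most $(r+1)^{2k}$. It shrinks by a factor of $1-\frac1{4k}$ in every round, and it is at least $1$ while $f$ is not constant. So there are $O(k^2\log r)$ rounds.

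\para{A small cover.}
By symmetry, assume that the cover is of $f^{-1}(0)$. Intersect its boxes with $Y$. For each non-empty intersection, mark a side that is good for $f$. Every player announces whether their input lies in a marked side. If nobody's does, then $x$ is in no box of the cover and the answer is $1$. Otherwise the first such player names the box, and its marked side replaces $Y_j$. A round takes $O(p+k)$ bits, and again there are $O(k^2\log r)$ rounds.
\end{proof}

As a by-product, the collapse of patterned non-determinism in \cite{Gav} holds for any number of players, with polynomial loss.

\begin{corollary}
Let $f=\bigvee_if_i$, where $D(f_i)\le d$ for all $i$. Suppose that the set $\{i:f_i(x)=1\}$ takes at most $2^\ell$ values, where $d,\ell\ge1$. Then $D(f)=O\big(k^2d\ell\,(d+\ell+k)\big)$.
\end{corollary}

\begin{proof}
Choosing one index from each non-empty pattern shows that $f^{-1}(1)$ is a union of at most $2^{d+\ell}$ boxes. View the patterns as points of a Boolean cube. The functions on this set of points have a basis of monomials that is closed under taking divisors, namely the standard monomials. It has at most $2^\ell$ members, so each has degree at most $\ell$. Every $f_i$ has rank at most $2^d$, so $f$ has rank at most $2^{\ell+d\ell}$. Apply Theorem~\ref{t:boxes}(ii).
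\end{proof}

\section{Deterministic partition arguments}\label{s:det}

\begin{theorem}\label{t:main}
Let $f:\X\to\OI$, let $S_1,\dots,S_h$ be separating cuts, and let $c\ge1$.
\begin{enumerate}[label=(\roman*),noitemsep]
\item If $R^{S_\ell}_{1/3}(f)\le c$ for all $\ell$ and $f$ has rank at most $r$ over some field, then $D(f)\le(kc)^{O(h)}\log^4r$.
\item If $D^{S_\ell}(f)\le c$ for all $\ell$, then $D(f)\le(kc)^{O(h)}$.
\end{enumerate}
In particular, if $D^S(f)\le c$ for every cut $S$, then $D(f)\le(kc)^{O(\log k)}$.
\end{theorem}

The cost in Theorem~\ref{t:rand} is polynomial in $1/\delta$, and we will need an exponentially small error. To obtain it, we apply the theorem with constant $\delta$ to the inputs of the minority value alone. Their correlation is only logarithmic in the inverse of their density.

\begin{lemma}\label{l:decr}
Let $F:\X\to\OI$ satisfy $R^{S_\ell}_{1/3}(F)\le c$ for all $\ell$. Suppose that $F$ equals $1$ on a fraction $\eps\in(0,\frac12]$ of a box $Y$. Then there is a box $B\subseteq Y$ on which this fraction is at most $(1-\frac1{24k})\eps$, and
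\[
\log\frac{|Y|}{|B|}\le(kc)^{O(h)}\log^2\frac1\eps.
\]
\end{lemma}

\begin{proof}
Let $\mu$ be uniform on $Y$, and let $P$ be $\mu$ conditioned on $F=1$. Then $\Gamma(P)\le\KL P\mu=\log\frac1\eps$. Apply Theorem~\ref{t:rand} with $\delta=\frac14$. By error reduction we may take $b=O(c\log k)$. Let $T$ be the transcript of the resulting protocol.

\para{One more bit distinguishes $P$ from $\mu$.}
Let $\theta$ be the largest distance, over $j$, between the distributions of $(T,x_j)$ under $P$ and under $\mu$. The distributions $T_P$ and $T_\mu$ of the transcript are then at distance at most $\theta$. By the triangle inequality, $\E_{\tau\sim T_P}\|P^j_\tau-\mu^j_\tau\|\le2\theta$ for every $j$. Each $\mu_\tau$ is a product distribution, so
\[
\tfrac34\le\E_{\tau\sim T_P}\widehat F(\tau)\le\E_{\tau\sim T_P}F(\mu_\tau)+2k\theta\le F(\mu)+(2k+1)\theta\le\tfrac12+3k\theta.
\]
Thus $\theta\ge\theta_0=\frac1{12k}$.

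Let the corresponding player append the outcome of the optimal test on $(T,x_j)$, and fix the coins. We obtain a deterministic protocol of cost $q=(kc)^{O(h)}\log^2\frac1\eps$ whose boxes $B$ satisfy $\sum_B(\mu(B)-P(B))_+\ge\theta_0$.

\para{One of its boxes is large and sparse.}
The boxes with $\mu(B)<2^{-q}\theta_0/4$ contribute at most $\theta_0/4$ to the sum. Those with $P(B)>(1-\theta_0/2)\mu(B)$ contribute at most $\theta_0/2$. So some box is of neither kind. The fraction of ones in it is $\eps P(B)/\mu(B)\le(1-\theta_0/2)\eps$.
\end{proof}

\begin{lemma}\label{l:clean}
If $F$ has rank at most $r$ and is non-zero on less than a $(2r)^{-k}$ fraction of a box $Y$, then $F$ vanishes on a box $B\subseteq Y$ with $|B|\ge2^{-k}|Y|$.
\end{lemma}

\begin{proof}
Write $F\in V_1\otimes\dots\otimes V_k$ with $\dim V_j\le r$, and start with $B_j=Y_j$. While some function in $V_j$ has a non-empty support in $B_j$ of size less than $|Y_j|/(2r)$, delete this support from $B_j$. Each deletion lowers the dimension of the restriction of $V_j$ to $B_j$. So there are at most $r$ deletions, and at the end $|B_j|\ge|Y_j|/2$.

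Every non-zero function in the restricted $V_j$ now has at least $|Y_j|/(2r)$ non-zero values. Minimal supports multiply under tensor products: take a non-zero fibre in the first direction, and apply induction to the slice through each of its non-zero entries. If $F$ did not vanish on $B$, it would therefore have at least $(2r)^{-k}|Y|$ non-zero values.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We begin with part (i).

\para{Every box contains a large monochromatic box.}
Given a box, let $F\in\{f,1-f\}$ equal $1$ on at most half of it. The rank of $F$ is at most $r+1$. Let $\eta=(2r+2)^{-k}$. Apply Lemma~\ref{l:decr} repeatedly, until the fraction of ones is below $\eta$. This takes $O(k\log\frac1\eta)$ applications, each with $\eps\ge\eta$. Then apply Lemma~\ref{l:clean}. The result is a monochromatic box of relative size at least $2^{-p}$, where
\[
p=(kc)^{O(h)}\log^3\tfrac1\eta=(kc)^{O(h)}\log^3r.
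\]
Part (i) now follows from Theorem~\ref{t:boxes}(i).

\para{Deterministic cuts bound the rank.}
For a cell $C$, let $V(C)$ be the span of the functions of $x_C$ obtained from $f$ by fixing the other inputs. Then $\dim V([k])\le1$. Let $C$ be a split of level $\ell$, and choose a basis of $V(C)$ among these restrictions of $f$. Viewed as a matrix indexed by $x_{C'}$ and $x_{C''}$, each basis element has rank at most $2^c$. The columns and the rows of these matrices span $V(C')$ and $V(C'')$, respectively. So both spaces have dimension at most $2^c\dim V(C)$.

Hence $f$ has rank at most $2^{hc}\le2^{kc}$, and part (ii) follows from part (i). For the last assertion take $h=\lceil\log k\rceil$.
\end{proof}

\begin{corollary}\label{c:logrank}
Suppose that every Boolean matrix of real rank at most $r$ has deterministic complexity at most $\beta(r)$, where $\beta(r)\ge1$. Then every $k$-party Boolean function of real tensor rank at most $r$ satisfies $D(f)\le(k\beta(r))^{O(\log k)}$.
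\end{corollary}

\begin{proof}
The matrix of every cut has rank at most $r$, so Theorem~\ref{t:main} applies with $c=\beta(r)$.
\end{proof}

So the two-party log-rank conjecture implies its $k$-party version from \cite{DKW} for each fixed $k$, and a quasi-polynomial version for poly-logarithmically many players. The two-party bound $\exp(O(\log^{1-\eps}r))$, for an absolute $\eps>0$, that is reported in \cite{OG} gives $D(f)\le r^{o(1)}$ for poly-logarithmically many players in the same way.

\section{Conclusions}

We have seen that for total functions the two-party cuts determine the multi-party complexity up to an exponent logarithmic in the number of players. This holds for deterministic protocols in the worst case, and for randomised protocols whenever the inputs have bounded correlation.

For estimating bounded functions the exponent $\Theta(\log k)$ is the truth. For deterministic computation of Boolean functions we have proved only the upper bound. Is $D(f)\le(kc)^{O(1)}$? Some dependence on $k$ is needed, as the parity of $k$ bits shows. By Theorem~\ref{t:lower}, a positive answer cannot come from improving Theorem~\ref{t:rand} in its present generality. By Theorem~\ref{t:boxes}(ii), a counterexample would need super-polynomial non-deterministic complexity for both values. It would also refute the multi-party log-rank conjecture with polynomial dependence on $k$.

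A second question concerns the cuts that isolate a single player. They form a separating family with $h=k-1$, for which Theorem~\ref{t:main} gives only $(kc)^{O(k)}$. Do these cuts alone determine $D(f)$ up to a quasi-polynomial?

\begin{thebibliography}{BJKS04}\small

\bibitem[BGK15]{BGK} R.~Bottesch, D.~Gavinsky and H.~Klauck. Correlation in hard distributions in communication complexity. \emph{RANDOM}, 2015.

\bibitem[BJKS04]{BJKS} Z.~Bar-Yossef, T.~S.~Jayram, R.~Kumar and D.~Sivakumar. An information statistics approach to data stream and communication complexity. \emph{J.~Comput.\ Syst.\ Sci.} 68(4), 2004.

\bibitem[CN04]{CN} I.~Csisz\'ar and P.~Narayan. Secrecy capacities for multiple terminals. \emph{IEEE Trans.\ Inf.\ Theory} 50(12), 2004.

\bibitem[Der22]{Der} H.~Derksen. The $G$-stable rank for tensors and the cap set problem. \emph{Algebra \& Number Theory} 16, 2022.

\bibitem[DF92]{DF} D.~Dolev and T.~Feder. Determinism vs.\ nondeterminism in multiparty communication complexity. \emph{SIAM J.~Comput.} 21(5), 1992.

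\bibitem[DKW11]{DKW} J.~Draisma, E.~Kushilevitz and E.~Weinreb. Partition arguments in multiparty communication complexity. \emph{Theor.\ Comput.\ Sci.} 412, 2011. arXiv:0909.5684.

\bibitem[Gav23]{Gav} D.~Gavinsky. Patterned non-determinism in communication complexity. arXiv:2311.02659, 2023.

\bibitem[GL14]{GL} D.~Gavinsky and S.~Lovett. En route to the log-rank conjecture: new reductions and equivalent formulations. \emph{ICALP}, 2014.

\bibitem[Gro09]{Gro} A.~Gronemeier. Asymptotically optimal lower bounds on the NIH-multi-party information complexity of the AND-function and disjointness. \emph{STACS}, 2009.

\bibitem[LS93]{LS} L.~Lov\'asz and M.~Saks. Communication complexity and combinatorial lattice theory. \emph{J.~Comput.\ Syst.\ Sci.} 47(2), 1993.

\bibitem[Mon08]{Mon} A.~Montanari. Estimating random variables from random sparse observations. \emph{European Trans.\ Telecommunications} 19(4), 2008.

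\bibitem[NW95]{NW} N.~Nisan and A.~Wigderson. On rank vs.\ communication complexity. \emph{Combinatorica} 15(4), 1995.

\bibitem[OG26]{OG} Our Goldbach. Massively collaborative mathematics in the AI era: open communities as a path to the frontier. arXiv:2612.38135, 2026, Section 4.4.

\bibitem[Raz92]{Raz} A.~Razborov. On the distributional complexity of disjointness. \emph{Theor.\ Comput.\ Sci.} 106(2), 1992.

\bibitem[RT12]{RT} P.~Raghavendra and N.~Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. \emph{SODA}, 2012.

\bibitem[Str91]{Str} V.~Strassen. Degeneration and complexity of bilinear maps: some asymptotic spectra. \emph{J.~Reine Angew.\ Math.} 413, 1991.

\end{thebibliography}

\end{document}
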